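\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cf}{\emph{cf.}\ }
\newcommand{\Lap}{\Delta}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[SYZ geometry at the positive vertex]{SYZ geometry at the positive vertex: running coupling and Taub-NUT type bubbles on compact Calabi-Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
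We describe, at every scale, the Ricci-flat metric around the positive vertices of the Fermat family of Calabi-Yau hypersurfaces near the large complex structure limit. The metric acquires a torus symmetry up to exponentially small errors, its coupling constants follow the renormalisation flow predicted by Y.~Li, and its innermost bubble is a Taub-NUT type metric on $\C^n$. On the quintic 3-fold this bubble is the metric constructed by Li.
\end{abstract}

\maketitle

\section{Introduction and Background Review}

This paper is motivated by the part of the Strominger-Yau-Zaslow (SYZ) picture \cite{SYZ,KS} which concerns the singular fibres. Near a large complex structure limit, a Calabi-Yau manifold should be fibred by almost flat tori, except over a discriminant locus where the curvature concentrates. For K3 surfaces the metric near the discriminant was found by Gross and Wilson \cite{GW}. For 3-folds the discriminant is expected to be a trivalent graph with \emph{positive} and \emph{negative} vertices. Y.~Li \cite{Li} built local metric models for both kinds, together with a complete metric on $\C^3$ which sits at the core of the positive one. His discussion in \cite[Sections 2.11, 3.10]{Li} amounts to the following prediction.

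\begin{conj}\label{conj}
Around a positive vertex of a compact Calabi-Yau 3-fold near the large complex structure limit, the Ricci-flat metric is almost $T^2$-invariant. At each scale it is close to a constant solution of the generalised Gibbons-Hawking ansatz, whose \emph{coupling constants} drift with the logarithm of the scale according to an explicit \emph{renormalisation flow}. At the smallest scale the \emph{Taub-NUT type metric} on $\C^3$ bubbles off.
\end{conj}

Since then the \emph{generic region} has been understood, first for the Fermat family \cite{LiF}, then for more hypersurfaces \cite{HJMM}, and finally for all polarised maximal degenerations \cite{Li26,BL}. For the Fermat family there are also regularity results on the limiting real Monge-Amp\`ere solution \cite{AHJMM}. The metric statements in these works discard a neighbourhood of the discriminant. Singular regions have been described for certain degenerations which collapse to an interval \cite{HSVZ,SZ}, and Ma \cite{Ma} has constructed Taub-NUT type metrics on $\C^n$ for $n\geq 4$. We are not aware of any earlier result which shows that a vertex model occurs in a compact Ricci-flat 3-fold.

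We prove Conjecture \ref{conj} for the Fermat quintic family, along with its analogue in every dimension. Let $n\geq 2$, $d=n+2$, and
\[
X_t=\{Z_1\cdots Z_d+t(Z_1^d+\dots+Z_d^d)=0\}\subset \mathbb{P}^{n+1},\qquad T=-\log|t|\gg 1 .
\]
Let $\Omega_t$ be the residue of $dZ_1\wedge\dots\wedge dZ_{d-1}$ divided by the defining polynomial, in the chart $Z_d=1$. Let $g_t$ be the Ricci-flat metric whose K\"ahler form $\omega_t$ lies in a multiple of $c_1(\mathcal{O}(1))$ and satisfies $\omega_t^n/n!=2^{-n}\sqrt{-1}^{n^2}\Omega_t\wedge\overline{\Omega}_t$. In this normalisation the generic torus fibres have size of order 1, and the diameter is of order $T$.

The \textbf{positive vertices} are the point $p=[0:\dots:0:w_0:1]$, where $w_0^d=-1$, and its images under the symmetries of $X_t$. On the quintic there are 50 of them. We shall see that near $p$ the complex manifold $X_t$ coincides with
\begin{equation}\label{model}
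Y=\{z_1\cdots z_n=F(\zeta)\},\qquad F(\zeta)=e^{(d-1)\zeta}-e^{-\zeta},\quad \zeta\in\C/2\pi\sqrt{-1}\Z,
\end{equation}
where $p$ is the point $z=0$, $\zeta=0$. The diagonal torus $\TT\subset SU(n)$ and the permutations of the $z_i$ generate a group $G$ acting on $Y$. For $c$ in $\fa=\{c\in\R^n:\sum c_i=0\}$, let $\xi_c$ be the vector field with flow $z_i\mapsto e^{sc_i}z_i$. The fields $J\xi_c$ generate $\TT$. The quadratic form
\[
\Gamma(c,c)=|\xi_c|^2
\]
gives the size and shape of the $\TT$-orbits, and its inverse is the matrix of coupling constants. We put
\begin{equation}\label{gamma}
\gamma_n=\frac{(n+2)\,n^{3/2}M_n}{2(n-1)\sqrt{2\pi}},
\end{equation}
where $M_n$ is the expected maximum of $n$ independent standard Gaussians.

\begin{thm}\label{thmA}
(\textbf{Emergent torus symmetry}, \cf Section \ref{sec2}) There are $\delta,c_0>0$ such that for small $t$ the ball $B(p,\delta T)\subset X_t$ is identified holomorphically with an open subset of $Y$. On it $|g_t-g|_{g_t}\leq e^{-c_0T}$, where $g$ is a $G$-invariant K\"ahler metric which is Ricci-flat on this ball.
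\end{thm}

\begin{thm}\label{thmB}
(\textbf{Running coupling}, \cf Section \ref{sec3}) Let $r=r_t$ be any scale with $(\log T)^{-1/n}\ll r\ll T$, and set
\[
\lambda=\big(\gamma_n\log(T/r)\big)^{-1/n}.
\]
As $t\to0$, the average of $|\lambda^{-2}\Gamma-I|$ over $B(p,r)$ tends to zero. Moreover $B(p,r)$ is within Gromov-Hausdorff distance $o(r)$ of the $r$-ball in the flat space $\R^n\times S^1$, where the circle has length $2\pi n^{-1/2}\lambda^{1-n}$.
\end{thm}

\begin{thm}\label{thmC}
(\textbf{Taub-NUT type bubble}, \cf Section \ref{sec4}) As $t\to0$, the pointed K\"ahler manifolds $(X_t,(\gamma_n\log T)^{2/n}g_t,p)$ converge smoothly to $(\C^n,g_\infty,0)$. Here $g_\infty$ is the unique complete $G$-invariant K\"ahler metric on $\C^n$ with the Euclidean volume form, such that
\begin{equation}\label{TN}
\sup|\xi_{e_1-e_2}|^2=2,\qquad \log|z|\leq C(1+\dist(0,z))\ \text{ for some } C.
\end{equation}
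For $n=2$ it is the Taub-NUT metric. For $n=3$ it is the $S_3$-symmetric Taub-NUT type metric of \cite{Li}.
\end{thm}

Thus as we zoom in on the vertex we see in turn $\R^n$, then $\R^n\times S^1$ at the scale $(\log T)^{(n-1)/n}$, then $\R^{n+1}$, and finally $(\C^n,g_\infty)$. In particular, any Gromov-Hausdorff limit of $(X_t,T^{-2}g_t)$ has tangent cone $\R^n$ at the vertex. The curvature in the core is of order $(\log T)^{2/n}$.

\begin{rmk}
On the quintic, let $(a_{ij})$ be the inverse of the Gram matrix of $\xi_{e_2-e_1},\xi_{e_3-e_1}$. Since $M_3=\frac{3}{2\sqrt\pi}$, Theorem \ref{thmB} reads
\[
a_{11}\sim a_{22}\sim-2a_{12}\sim\Big(\frac{15}{4\pi}\log\frac Tr\Big)^{2/3}.
\]
The symmetric renormalisation flow of \cite[Section 3.10]{Li} is $da_{11}/d\log r=-a_{11}^{-1/2}$, for one zero of $F$ per unit length of the period. Our $F$ has $5$ zeros in a period $2\pi$, which multiplies the right side by $5/2\pi$. So the prediction holds with its exact constant.
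\end{rmk}

\begin{rmk}
We do not treat the negative vertices, the edges at distance comparable to $T$ from $p$, or the existence of special Lagrangian fibrations. The permutation symmetry of the Fermat family is used in an essential way.
\end{rmk}

\begin{notation}
We write $k=n-1$, $B_r=B(p,r)$ and $dd^c=2\sqrt{-1}\partial\bar\partial$. The average over a set $B$ is $\avg_B$. Constants $C$ may change from line to line, and never depend on $t$ or on the scale.
\end{notation}

\subsection{Generalised Gibbons-Hawking ansatz}\label{GH}

We recall the ansatz \cite{Zh}, \cite[Section 1.2]{Li} in the form that we need. Besides the \emph{periodic case} (\ref{model}) we allow the \emph{affine case} $F(\zeta)=\zeta\in\C$, in which $Y=\C^n$. The form $\Omega=d\log z_2\wedge\dots\wedge d\log z_n\wedge d\zeta$ is a holomorphic volume form on $Y$, and we put $d\Vol_\Omega=2^{-n}\sqrt{-1}^{n^2}\Omega\wedge\overline\Omega$.

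Let $N=Y\cap\{|z_i|<A,\ |\mathrm{Re}\,\zeta|<A'\}$, with $A,A'\leq\infty$. Let $\omega=dd^cK$ be a K\"ahler form on $N$, with $K$ invariant under $G$. Note that $\Lap K=n$. There are two $S_n$-equivariant maps to $\fa$:
\begin{itemize}
\item the \textbf{moment map} $\mu$, defined by $\langle\mu,c\rangle=\xi_cK$, so that $\nabla\langle\mu,c\rangle=\xi_c$;
\item the \textbf{logarithm map} $x$, which is the orthogonal projection of $(\log|z_i|)_i$.
\end{itemize}

The map $\pi=(\mu,\zeta)$ is a homeomorphism from $N/\TT$ onto an open set. Indeed, where $F\neq0$ the function $K$ is strictly convex in $x$ and $\mu=\partial_xK$. On a divisor $\{z_i=0\}$ the same holds on each toric stratum, and $\mu_j\geq\mu_i$, with equality exactly when $z_j=0$. So $\pi$ is injective on the topological manifold $N/\TT$, and invariance of domain applies. The locus $\mu=0$ is $|z_1|=\dots=|z_n|$. The singular orbits map to a set of codimension three.

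Suppose that $\omega^n/n!=d\Vol_\Omega$ on some invariant region. There $\mu$ and $\zeta$ are harmonic, and $\Gamma(c,c)$ is subharmonic. The quotient metric and the pushforward of the volume are
\begin{equation}\label{base}
\Gamma^{-1}(d\mu,d\mu)+W|d\zeta|^2,\qquad c_nW\,d\mu\,d^2\zeta,\qquad\text{where } W=(n\det\Gamma)^{-1}
\end{equation}
and $c_n$ is the volume of $\TT$. Where $F\neq0$, the function $\Phi=\langle\mu,x\rangle-K$ on the base satisfies $\partial_\mu\Phi=x$, $\partial^2_\mu\Phi=\Gamma^{-1}$ and $\Lap_\zeta\Phi=-W$.

The topology enters through a \textbf{distributional equation}. The measure $\Lap\log|z_i|$ is $2\pi$ times the volume measure of $\{z_i=0\}$, and this volume pushes forward to $c_n\,d\mu$. Hence
\begin{equation}\label{source}
\pi_*(\Lap x\;d\Vol)=2\pi c_n\,q(\mu)\,d\mu\otimes\sum_{F(\zeta_0)=0}\delta_{\zeta_0}.
\end{equation}
Here $q(\mu)$ is the projection of $e_i$ to $\fa$ on the sector where $\mu_i$ is the smallest coordinate. In particular $\langle q(\mu),\mu\rangle=\min_i\mu_i$.

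\subsection{Input from pluripotential theory}

Let $h_t$ be a Hermitian metric on $\mathcal O(1)|_{X_t}$ whose curvature is a multiple of $\omega_t$. Put $u_i=T^{-1}\log|Z_i|_{h_t}$ and $u=(u_1,\dots,u_d)$. We use three known facts.
\begin{itemize}
\item[(K1)] The volume of $X_t$ is comparable to $T^n$ \cite{BJ}, so $[\omega_t]$ is comparable to $Tc_1(\mathcal O(1))$. The diameter is at most $CT$ \cite{LT}.
\item[(K2)] The volume concentrates on the essential skeleton \cite{BJ}. That is, $\sum u_i-d\max u_i=-1+o(1)$ outside a set which carries a proportion $o(1)$ of the volume.
\item[(K3)] There is a permutation invariant convex function $\psi$ on $\R^d$, with $\psi(u)-\max u_i$ bounded, such that $\psi(u)\to0$ uniformly on $X_t$ after a suitable scaling of $h_t$.
\end{itemize}
Fact (K3) combines two theorems (see also \cite{LiF}). The Calabi-Yau potentials converge uniformly to the non-archimedean one in the hybrid topology \cite{Li25}, and for this family the latter is the restriction of a symmetric toric metric \cite{HJMM}. The subgradients of $\psi$ lie in the standard simplex. So $\psi$ is nondecreasing in each variable, and it extends by monotonicity when some coordinates are $-\infty$.

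\subsection{Analysis on Ricci-flat balls}

Let $B_r$ be a ball such that $B_{10r}$ is Ricci-flat and relatively compact, and $\partial B_{3r}\neq\emptyset$. When $\Lap v$ is a measure we write $\norm{\Lap v}_r=r^2|\Lap v|(B_r)/\Vol(B_r)$. We use the Bishop-Gromov inequality and the following standard estimates \cite{CY,SC,CC}. Their constants depend only on $n$, however collapsed the ball may be.
\begin{itemize}
\item[(A1)] If $v\geq0$ is subharmonic, then $\sup_{B_{r/2}}v\leq C\avg_{B_r}v$.
\item[(A2)] If $\Lap v\geq-b$, then $\avg_{B_r}(\sup_{B_{2r}}v-v)\leq C(\sup_{B_{2r}}v-\sup_{B_r}v+br^2)$.
\item[(A3)] $\sup_{B_{r/2}}(|v|+r|\nabla v|)\leq C(\avg_{B_r}|v|+r^2\sup_{B_r}|\Lap v|)$.
\item[(A4)] The Dirichlet Green operator splits $v=h+v_1$ on $B_r$, with $h$ harmonic and $\avg_{B_r}|v_1|\leq C\norm{\Lap v}_r$. For some $\nu>1$,
\[
(\avg_{B_{r/2}}|v|^\nu)^{1/\nu}+r\avg_{B_{r/2}}|\nabla v|\leq C(\avg_{B_r}|v|+\norm{\Lap v}_r).
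\]
\item[(A5)] If $\Lap v$ has a sign, then $\norm{\Lap v}_r\leq C\avg_{B_{2r}}|v|$.
\end{itemize}

\subsection{Synopsis}

Fact (K3) determines the K\"ahler potential only to precision $o(T^2)$, while the bubble lives at a precision below $1$. We cross the intermediate scales by a priori estimates, with no gluing.

The first step shows that a metric ball of radius $\delta T$ stays inside the local model. The derivative of the potential along $\TT$ is then an almost harmonic function with mean zero on short orbits, so it decays exponentially.

The main step rests on the observation that \emph{$x$ and $\mu$ satisfy linear equations for the Laplacian of the unknown metric}. A constant solution is characterised by $x=\lambda^{-2}\mu$. The deviation from this relation can therefore be propagated from scale to scale by linear theory, with an explicit source term which drives the renormalisation flow. The scheme is an improvement of flatness in the manner of Caffarelli \cite{Caf}, combined with ideas from the almost splitting theory of Cheeger and Colding \cite{CC}. The bubble is identified by a blow-down argument in the spirit of Sz\'ekelyhidi \cite{Sz2}.

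\section{Emergence of Torus Symmetry}\label{sec2}

In this Section we prove Theorem \ref{thmA}. All balls and gradients refer to $g_t$.

\subsection{Complex geometric perspective}

Work in the chart $Z_d=1$ with $Z_1,\dots,Z_n$ small. Put $S=Z_1^d+\dots+Z_n^d$ and
\[
Z_i=(1+S)^{\frac{d-1}{dn}}(t/w_0)^{1/n}z_i\quad(i\leq n),\qquad Z_{n+1}=(1+S)^{1/d}w_0e^{\zeta}.
\]
This change of coordinates commutes with $S_n$, and turns the equation of $X_t$ into (\ref{model}). For $\eta\leq\frac1{2n}$ we thereby regard
\[
N_\eta=Y\cap\{|z_i|<e^{\eta T},\ |\mathrm{Re}\,\zeta|<\eta T\}
\]
as an open subset of $X_t$, and we set $N=N_{1/2n}$. Taking residues gives $\Omega_t=\pm H\Omega$, where $H$ is a holomorphic function of $Z_1,\dots,Z_n$ of the form $1+O(|Z|^d)$. So $H-1$ and its derivatives along $\TT$ are $O(e^{-T/2})$ on $N$.

A multiple $K$ of $\log|Z_d|_{h_t}$ is an $S_n$-invariant potential for $\omega_t$ on $N$. By (K1) and (K3) it satisfies $|K|\leq CT^2$.

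\begin{lem}\label{local}
(\textbf{Localisation}) For every $\eta>0$ there is $\delta>0$ such that $B_{\delta T}\subset N_\eta$ for all small $t$.
\end{lem}

\begin{proof}
Otherwise there are $t_j\to0$ and points $P_j\notin N_\eta$ with $\dist(P_j,p)=o(T)$. Pass to a subsequence along which $u(P_j)\to v\in[-\infty,\infty)^d$, and $\sup_{B_{\delta T}}u_i$ converges to a number $U_i(\delta)$ for every dyadic $\delta$.

By (K1), the ball $B_{\delta T}$ carries a proportion at least $\delta^{2n}/C$ of the volume. So (K2) and (K3) bound $U_i(\delta)$ independently of $\delta$. Let $U_i$ be the monotone limit as $\delta\to0$, and let $M=\max U_i$. Clearly $v\leq U$. Since $\Lap u_i\geq-CT^{-2}$, estimate (A2) gives
\[
\lim_{\delta\to0}\limsup_{j\to\infty}\avg_{B_{\delta T}}|u-U|=0 .
\]
Using (K2) and (K3) again, we find $\psi(U)=0$ and $\sum U_i=dM-1$.

We claim that $\max v_i=M$. Suppose $\max v_i\leq M-\epsilon$, and let $U'_i=\min(U_i,M-\epsilon)$. Then $v\leq U'$, so $\psi(U')\geq0$ by (K3). Take a subgradient $y$ of $\psi$ at $U'$ which is invariant under the stabiliser of $U'$. By symmetry and convexity $(y_i-y_l)(U'_i-U'_l)\geq0$, so $y_i\geq1/d$ whenever $U'_i$ is maximal. Hence $\psi(U)\geq\psi(U')+\epsilon/d>0$, a contradiction.

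The same argument applies to the constant sequence $p$, where $u_1=\dots=u_n=-\infty$ and $u_{n+1}=u_{n+2}$. It shows that $U_{n+1}=U_{n+2}=M$. The group $S_n$ acts isometrically and fixes $p$, so $U_1=\dots=U_n$, and their common value must be $M-1/n$.

If $v_{n+1}\neq v_{n+2}$, then $v$ attains its maximum $M$ at only one index. The equation of $X_t$ then gives $\sum v_i=dM-1=\sum U_i$. This forces $v=U$, which is absurd. So $v_{n+1}=v_{n+2}=M$, and $v_i\leq M-1/n$ for $i\leq n$. This means that $P_j\in N_\eta$ for large $j$, contrary to assumption.
\end{proof}

\subsection{Exponential decay along the torus}

\begin{lem}\label{expdecay}
There are $\delta_1,c_1>0$ such that on $B_{\delta_1T}$,
\[
|\xi_c|\leq C|c|,\qquad |K\circ\sigma-K|\leq e^{-c_1T}\quad\text{for all }\sigma\in\TT.
\]
\end{lem}

\begin{proof}
Choose $\delta_1$ with $B_{10\delta_1T}\subset N_{1/4n}$, and fix $c\in\fa\cap\Z^n$. Let $\chi$ be a cutoff function of $T^{-1}\log|z_i|$ and $T^{-1}\mathrm{Re}\,\zeta$, supported in $N$ and equal to $1$ on $N_{1/4n}$. We have $|\xi_c|^2=\xi_c\xi_cK+(J\xi_c)(J\xi_c)K$, and both vector fields preserve $d\Vol_\Omega$. Therefore
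\[
\int\chi|\xi_c|^2d\Vol_\Omega=\int K\,\xi_c\xi_c\chi\;d\Vol_\Omega\leq CT^n.
\]
The squared norm of a holomorphic vector field on a Ricci-flat manifold is subharmonic. Balls of radius $\delta_1T$ have volume at least $T^n/C$. So (A1) gives $|\xi_c|\leq C$ on $B_{5\delta_1T}$.

Let $\phi=(J\xi_c)K$. Since $\Lap K=n$, estimate (A3) gives $|\nabla K|\leq CT$, and so $|\phi|\leq CT$ on $B_{5\delta_1T}$. Differentiating the Monge-Amp\`ere equation gives $\Lap\phi=(J\xi_c)\log|H|^2=O(e^{-T/2})$. The orbits of $J\xi_c$ are circles of bounded length, and $\phi$ vanishes somewhere on each of them. For a large constant $L$ and $r\leq4\delta_1T$, we deduce from (A3) that
\[
\sup_{B_r}|\phi|\leq C\sup_{B_{r+C}}|\nabla\phi|\leq\frac CL\sup_{B_{r+2L}}|\phi|+CLe^{-T/2}.
\]
Fix $L\geq2C$ and iterate about $\delta_1T/L$ times. This makes $\phi$ exponentially small on $B_{2\delta_1T}$. Now integrate along $\TT$.
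\end{proof}

\subsection{Perturbation into an invariant metric}

\begin{proof}[Proof of Theorem \ref{thmA}]
Fix $\eta\ll c_1$. By Lemma \ref{local} there is $\delta<\delta_1/10$ with $B_{10\delta T}\subset N_\eta$. Below, $\Lambda$ denotes any quantity bounded by $e^{C\eta T}$, with $C$ independent of $\eta$.

The functions $z_i,e^{\pm\zeta}$ embed $Y$ as a smooth affine variety, and induce a $G$-invariant metric $g_0$. The geometry of an affine variety is polynomially bounded. So $N_\eta$ is covered by holomorphic coordinate balls of radius $\Lambda^{-1}$, in which $g_0$, $\Omega$, their inverses, and any fixed number of their derivatives are bounded by $\Lambda$.

Applying (A3) to $z_i$ and $e^{\pm\zeta}$ gives $g_t\geq\Lambda^{-1}g_0$ on $B_{9\delta T}$. The volume form then gives $g_t\leq\Lambda g_0$. Calabi's third order estimate depends polynomially on these bounds \cite{SW}. Together with Schauder estimates, it bounds the first six derivatives of $K$ by $\Lambda$ on $B_{8\delta T}$.

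Let $\bar K$ be the $\TT$-average of $K$. It is the potential of a $G$-invariant K\"ahler metric $\bar g$ on $N$. Interpolating with Lemma \ref{expdecay}, we find that $K-\bar K$ is at most $\Lambda e^{-c_1T/3}$ in $C^4$ on $B_{7\delta T}$. Hence $d\Vol_\Omega=(1+E)\,d\Vol_{\bar g}$, with $E$ exponentially small in $C^1$.

We remove $E$ by a cutoff iteration, as in \cite{Sz1,Li}. The equation for a correction $v$ has the form $\Lap_{\bar g}v=E-Q(dd^cv)$, where $Q$ collects the terms of order at least two. Let $D$ be the $\bar g$-ball of radius $6\delta T$ about $p$. Let $\chi$ be an invariant cutoff function with derivatives bounded by $\Lambda$, supported in $B_{5\delta T}$ and equal to 1 on $B_{4\delta T}$. Consider
\[
\Lap_{\bar g}v=\chi\big(E-Q(dd^cv)\big),\qquad v\in H^1_0(D).
\]
The barrier $\bar K$ shows that the Dirichlet Green operator has norm at most $CT^2$ on $L^\infty$. Interior Schauder estimates on the support of $\chi$ lose only a factor $\Lambda$. Since $\eta\ll c_1$, the contraction principle gives an invariant solution which is exponentially small in $C^{2,1/2}$ on the support of $\chi$. It is smooth on $B_{4\delta T}$ by elliptic regularity.

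Let $\chi'$ be a similar cutoff, supported in $B_{3\delta T}$ and equal to 1 on $B_{2\delta T}$. Then $\bar K+\chi'v$ is the potential of a $G$-invariant K\"ahler metric $g$ on $N$. On $B_{2\delta T}$ it is exponentially close to $g_t$ and has volume form $d\Vol_\Omega$.
\end{proof}

\section{Running Coupling}\label{sec3}

This Section is local. We work with a $G$-invariant metric as in Section \ref{GH}, and forget the compact manifold. Whenever we use a ball $B_r$, it is understood that $B_{100r}$ is relatively compact in $N$ and has volume form $d\Vol_\Omega$.

\begin{notation}
For $\lambda>0$ we use the normalised projection
\[
\pi_\lambda=(m,\hat\zeta)=\big(\lambda^{-1}\mu,\ n^{-1/2}\lambda^{-k}\zeta\big).
\]
It takes values in the flat space $E_\lambda=\fa\times\C/\sqrt{-1}\ell\Z$. Here $\ell=2\pi n^{-1/2}\lambda^{-k}$ in the periodic case, and $\ell=\infty$ in the affine case. We put $\hat\Gamma=\lambda^{-2}\Gamma$ and $\hat W=(\det\hat\Gamma)^{-1}$. The pair $(r,\lambda)$ is called \textbf{$\delta$-flat} if
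\[
\hat\Gamma\leq2\ \text{ on }B_r,\qquad\avg_{B_r}|\hat\Gamma-I|\leq\delta.
\]
Its \textbf{excess} and \textbf{source strength} are
\[
e(r,\lambda)=\frac\lambda r\avg_{B_r}|x-\lambda^{-2}\mu|,\qquad s(r,\lambda)=\frac{\lambda}{\min(r,\ell)}.
\]
In the periodic case $s$ is comparable to $\lambda^n+\lambda/r$. Finally we define a nondecreasing function $\lambda(r)$ by
\[
2\lambda(r)^2=\sup_{B_r}\Gamma(\alpha,\alpha),\qquad\alpha=e_i-e_j.
\]
By symmetry it does not depend on the root $\alpha$.
\end{notation}

The values $\Gamma(\alpha,\alpha)$ on the roots determine $\Gamma$. So (A2) and (A1) show that, for small $\delta$,
\begin{equation}\label{pinch}
\lambda(r)\geq(1-\delta)\lambda(4r)\quad\Longrightarrow\quad(r,\lambda(r))\text{ is $C\delta$-flat.}
\end{equation}

The main result of this Section says that crude bounds at one large scale determine the coupling at all smaller scales.

\begin{thm}\label{universal}
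(\textbf{Local universality}) In the periodic case, consider a family of metrics and radii $R\to\infty$ such that, for a fixed $C_0$,
\begin{equation}\label{hyp}
|\xi_c|\leq C_0|c|\ \text{ and }\ |z_i|\leq e^{C_0R}\ \text{ on }B_{100R},\qquad\Vol(B_R)\geq R^n/C_0.
\end{equation}
Put $\lambda_*=(\gamma_n\log R)^{-1/n}$.
\begin{enumerate}
\item If $\lambda_*\ll r\ll R$, then $\lambda(r)^{-n}\sim\gamma_n\log(R/r)$, and $(r,\lambda(r))$ is $o(1)$-flat.
\item If $r=L\lambda_*$ with $L$ large and fixed, then for large $R$ the pair $(r,\lambda_*)$ is $C/L$-flat, $e(r,\lambda_*)\leq C/L$, and $|\lambda(r)/\lambda_*-1|\leq C/L$.
\end{enumerate}
\end{thm}

\subsection{Geometric aspects}

The lemmas in this subsection and the next apply to both the periodic and the affine case.

\begin{lem}\label{chart}
(\textbf{The base is almost Euclidean}) Given $0<\epsilon\leq10^{-2}$, there is $\delta>0$ such that every $\delta$-flat pair $(r,\lambda)$ has the following properties.
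\begin{enumerate}
\item $\big|\dist(P,\TT Q)-|\pi_\lambda P-\pi_\lambda Q|\big|\leq\epsilon r$ for $P,Q\in B_{r/4}$, and also for $Q=p$, $P\in\overline B_{r/2}$.
\item $\pi_\lambda(B_{r/2})$ contains the ball of radius $r/3$ in $E_\lambda$.
\item $\norm{\Lap x}_r\leq Cs(r,\lambda)\,r/\lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
By (\ref{base}), the quotient metric on $E_\lambda$ is $\hat g=\mathrm{diag}(\hat\Gamma^{-1},\hat W,\hat W)$. The volume pushes forward to $c_n\lambda^k\hat W$ times Lebesgue measure. Let $\mathcal V=\int_{\pi_\lambda(B_r)}\hat W$. Since $\hat\Gamma\leq2$, we have $\hat W\geq2^{-k}$ and $|\hat g-I|\leq C\hat W|\hat\Gamma-I|$. Hence
\begin{equation}\label{L1}
\int_{\pi_\lambda(B_r)}|\hat g-I|\leq C\delta\,\mathcal V.
\end{equation}
By (A1) we have $\hat\Gamma\leq1+C\delta$ on $B_{r/2}$. So $\pi_\lambda$ increases lengths there by at most a factor $1+C\delta$, which gives one inequality in (1).

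For the other, consider $f=\min(\dist(\cdot,\TT Q),r/2)$. It descends to $\pi_\lambda(B_r)$, and extends continuously to $E_\lambda$ by the constant $r/2$. It is locally Lipschitz off a set of codimension three. By (\ref{L1}) its Euclidean gradient satisfies $\int(|Df|-1)_+\leq C\delta\mathcal V$.

Let $\delta\ll\tau^{2n}$. By Bishop-Gromov, $\hat W\leq2$ on at least half of each of the balls $B(P,\tau r)$ and $B(Q,\tau r)$. So their images have Lebesgue measure at least $\tau^{2n}\mathcal V/C$. The segment inequality \cite{CC} on $E_\lambda$ gives a segment joining the two images along which the integral of $(|Df|-1)_+$ is at most $C\delta\tau^{-2n}r$. Thus
\[
f(P)\leq|\pi_\lambda P-\pi_\lambda Q|+C(\tau+\delta\tau^{-2n})r,
\]
which proves (1).

In particular $|\pi_\lambda|>r/3$ on $\partial B_{r/2}$. As $\pi_\lambda$ is open, (2) follows. By (2), $\Vol(B_r)\geq\lambda^kr^{k+1}\min(r,\ell)/C$. By (\ref{source}), $|\Lap x|(B_r)\leq C(\lambda r)^k$. This proves (3).
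\end{proof}

We fix $\delta_0$ so that the lemma holds with $\epsilon=10^{-2}$. Since $\hat W\leq2$ on most of $B_r$, the quantity $\mathcal V$ is comparable to the volume of an $r$-ball in $E_\lambda$.

\subsection{Harmonic analysis}

We regard a $\TT$-invariant function on $B_r$ as a function of $(m,\hat\zeta)/r\in\fa\times\C$, periodic in the imaginary direction. Averages over balls in $\fa\times\C$ and in its quotient are comparable, uniformly in the period. Let $\mathfrak B$ be the ball of radius $1/8$ in $\fa\times\C$.

\begin{lem}\label{linear}
(\textbf{Linearisation}) Let $(r_j,\lambda_j)$ be $\delta_j$-flat for a sequence of metrics, with $\delta_j\to0$. Let $v_j$ be $\TT$-invariant functions with $\avg_{B_{r_j}}|v_j|+\norm{\Lap v_j}_{r_j}\leq C$. Then a subsequence converges in $L^1(\mathfrak B)$ to a function $v$, and
\begin{equation}\label{swap}
\int_{\mathfrak B}(1+|v_j|)\,|\hat W-1|\to0 .
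\end{equation}
The Euclidean Laplacian of $v$ is the weak limit of the measures $r_j^2(\Lap v_j)\hat W$.
\end{lem}

\begin{proof}
The Euclidean gradient is bounded by $C\hat W|\nabla v_j|$. So (A4) bounds $v_j$ in $W^{1,1}(\mathfrak B)$, which gives the convergent subsequence. The function $|\hat\Gamma-I|$ is bounded and has average at most $\delta_j$. H\"older's inequality and the $L^\nu$ bound of (A4) therefore give $\avg_{B_{r_j/2}}(1+|v_j|)|\hat\Gamma-I|\to0$. This implies (\ref{swap}).

A test function $\chi$ on $\mathfrak B$, summed over the periods, pulls back to a compactly supported function on $B_{r_j/2}$, by Lemma \ref{chart}. Since $\mu$ and $\zeta$ are harmonic, $r_j^2\Lap\chi$ equals the Euclidean Laplacian of $\chi$ up to an error $O(|\hat\Gamma-I||D^2\chi|)$. Integration by parts gives the last claim.
\end{proof}

By (\ref{swap}) we may pass freely between Riemannian and Lebesgue averages. For $v_j=(x-\lambda_j^{-2}\mu)/A_j$, equation (\ref{source}) shows that the measures in the lemma are
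\begin{equation}\label{source2}
2\pi A_j^{-1}\,q(m)\,dm\otimes\sum\delta_{\mathrm{roots}}.
\end{equation}
In the periodic case the roots form a lattice on the imaginary axis, with spacing $\ell_j/(dr_j)$. In the affine case there is a single root at $0$.

\begin{lem}\label{equiv}
(\textbf{Flatness and excess})
\begin{enumerate}
\item If $(r,\lambda)$ is $\delta_0$-flat, then $\avg_{B_{r/2}}|\hat\Gamma-I|\leq C(e+s)$, and $\hat\Gamma\leq1+C(e+s)$ on $B_{r/4}$.
\item Suppose $(r_j,\lambda_j)$ is $\delta_j$-flat, with $\delta_j\to0$ and $s_j$ bounded. Then $e(r_j/16,\lambda_j)=o(1+e_j)$. If $e_j$ is bounded, then also $s_j\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
We have the identity
\[
\xi_c\langle x-\lambda^{-2}\mu,c'\rangle=\langle c,c'\rangle-\hat\Gamma(c,c').
\]
Since $|\xi_c|\leq2\lambda|c|$, part (1) follows from (A4), Lemma \ref{chart}(3) and (A1).

For (2), let $v_j=\lambda_jr_j^{-1}(x-\lambda_j^{-2}\mu)$. Its derivative in $m/r_j$ is $\hat\Gamma^{-1}-I$, which tends to zero in $L^1$ by (\ref{L1}). For fixed $\zeta$, the mean of $v_j$ over a round ball centred at $m=0$ vanishes by equivariance. So $v_j\to0$ in $L^1(\mathfrak B)$ by the Poincar\'e inequality in $m$. Applying (\ref{swap}) to $v_j/(1+e_j)$ gives the first claim.

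If $e_j$ is bounded, then the measures (\ref{source2}) with $A_j=r_j/\lambda_j$ tend weakly to zero. Pair them with $m$ times a nonnegative bump function. The result is at most $-s_j/C$, because $\langle q(m),m\rangle=\min_im_i$. Hence $s_j\to0$.
\end{proof}

\begin{lem}\label{improve}
(\textbf{Improvement of flatness}) There are $\theta,\epsilon_0>0$ with the following property. If $(r,\lambda)$ is $\delta_0$-flat and $e+s\leq\epsilon_0$, then there is $\lambda'$ with $|\lambda'/\lambda-1|\leq C(e+s)$, such that $(\theta r,\lambda')$ is $C(e+s)$-flat and
\[
e(\theta r,\lambda')\leq\theta^{3/4}e+Cs.
\]
\end{lem}

\begin{proof}
By Lemma \ref{equiv}(1), the pair $(r/4,\lambda)$ is $C(e+s)$-flat. On $B_{r/4}$ use (A4) to write $\lambda r^{-1}(x-\lambda^{-2}\mu)=h+v_1$. Then $h$ is harmonic, $\TT$-invariant and $S_n$-equivariant. We have $\avg|v_1|\leq Cs$ and $\avg|h|\leq C(e+s)$.

An equivariant Euclidean harmonic function from $\fa\times\C$ to $\fa$ vanishes at $m=0$. By Schur's lemma its linear part is a multiple of $m$. Apply Lemma \ref{linear} to $h/(e+s)$ and argue by contradiction. We find that for any small $\theta$, once $e+s$ is small enough, there is $|b|\leq C(e+s)$ with
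\[
\avg_{B_{\theta r}}|h-bm/r|\leq C\theta^2(e+s),
\]
where $C$ does not depend on $\theta$. Define $\lambda'^{-2}=\lambda^{-2}(1+b)$. Then $e(\theta r,\lambda')\leq C\theta e+C_\theta s$. Fix $\theta$ with $C\theta\leq\theta^{3/4}$. The flatness of $(\theta r,\lambda')$ follows from that of $(r/4,\lambda)$.
\end{proof}

\begin{prop}\label{persist}
(\textbf{Flatness persists}) Let $\epsilon_1$ be small enough. Suppose $(r_0,\lambda_0)$ is $\delta_0$-flat with $e+s\leq\epsilon_1$. Let $r\leq r_0/4$, and suppose $\lambda(r')\leq\epsilon_1r'$ for all $r'\in[r,r_0/4]$. Put
\[
\mathcal E=C\big(\epsilon_1(r/r_0)^{3/4}+s(r,\lambda(r))\big).
\]
Then $\mathcal E\leq C\epsilon_1$, the pair $(r,\lambda(r))$ is $\mathcal E$-flat, $e(r,\lambda(r))\leq\mathcal E$, and $1-\lambda(r/2)/\lambda(r)\leq\mathcal E$. The constants do not depend on $\epsilon_1$.
\end{prop}

\begin{proof}
Iterate Lemma \ref{improve} to obtain pairs $(r_j,\lambda_j)$, with $r_j=\theta^jr_0$. By Lemma \ref{equiv}(1),
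\[
\lambda(r')=\lambda_j\big(1+O(e_j+s_j)\big)\quad\text{for }\theta r_j/8\leq r'\leq r_j/4 .
\]
Since $\lambda(\cdot)$ is nondecreasing, this and the hypothesis keep $s_j\leq C\epsilon_1$. Then $e_j\leq C\epsilon_1$ by induction, so the iteration continues until it reaches $r$.

As $\lambda_{j+1}/\lambda_j=1+O(\epsilon_1)$, we have $s_{j-i}\leq(1+C\epsilon_1)^is_j$. Summing the recursion gives $e_j\leq\theta^{3j/4}\epsilon_1+Cs_j$. All the claims follow from this and Lemma \ref{equiv}(1).
\end{proof}

\subsection{Entering the perturbative regime}

From now on we assume (\ref{hyp}). These bounds contain no small parameter, so we must first find a scale at which to start the iteration.

\begin{prop}\label{start}
For every $\epsilon>0$ there is $c_\epsilon>0$ such that, for all large $R$, there is an $\epsilon$-flat pair $(r_0,\lambda_0)$ with $e+s\leq\epsilon$, $c_\epsilon R\leq r_0\leq R$ and $\lambda_0\geq c_\epsilon$.
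\end{prop}

\begin{proof}
We consider the scales $16^{-J}R\leq r\leq R$, where $J$ is fixed and $R$ is large depending on $J$. The constants below are independent of $J$.

\emph{Step 1. The source is bounded.} Let $y=\mathrm{Re}\,\zeta$ and $F_0=d\max(y,0)-y$. The difference $\log|F|-F_0$ has logarithmic singularities, and decays exponentially in $|y|$. The part of $\{|z_i|\leq e^{C_0R}\}$ over a given $\zeta$ has volume at most $C(R+|\log|F||)^k$. Hence
\[
\int_{B_{2R}}\big|\log|F|-F_0\big|\leq CR^k .
\]
On the other hand $\Vol(B_r)\geq(r/R)^{2n}R^n/C$. By (\ref{base}) we have $|\nabla y|\leq C$, so $|F_0|\leq Cr$ on $B_{2r}$. Thus $\avg_{B_{2r}}|\log|F||\leq Cr$ for large $R$.

The functions $\log|z_i|$ are subharmonic, and their sum is $\log|F|$. So (A5) gives $\norm{\Lap x}_r\leq Cr$. Put $M(r)=r^{-1}\avg_{B_r}|x|$. The upper bound on $\log|z_i|$ gives $M(R)\leq C$.

\emph{Step 2. The torus shrinks more slowly than any power.} The harmonic part of $x$ on $B_r$ vanishes at $p$, by equivariance. So (A3) and (A4) give
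\[
M(\vartheta r)\leq CM(r)+C_\vartheta\quad\text{for }\vartheta\leq1/2,
\]
with $C$ independent of $\vartheta$. Iterating with small $\vartheta$, we obtain $M(r)\leq C_\sigma(R/r)^\sigma$ for every $\sigma>0$. By (A4), the same bound holds for $\avg_{B_{r/2}}|\nabla x|$. But $|c|^2=\xi_c\langle x,c\rang\leq|\xi_c||\nabla x||c|$. Hence $\lambda(r)\geq C_\sigma^{-1}(r/R)^\sigma$.

\emph{Step 3. Choice of scale.} Fix a small $\delta$, and consider the radii $r=16^{-j}R$ for $1\leq j\leq J$. Take $\sigma\ll\delta$ and then $J$ large. By Step 2, the inequality $\lambda(r)\geq(1-\delta)\lambda(16r)$ fails for at most a quarter of these radii.

Volume doubling gives $1+M(r/16)\leq C_1(1+M(r))$, for some $C_1>1$. Also $1+M\geq1$ and $M(R)\leq C$. Therefore
\begin{equation}\label{doubling}
1+M(r/16)\geq C_1^{-2}(1+M(r))
\end{equation}
for at least half of the radii. By (\ref{pinch}), some radius $r$ satisfies (\ref{doubling}) and has $(r,\lambda)$ $C\delta$-flat, where $\lambda=\lambda(r)$.

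\emph{Step 4. The excess and the source are small.} Since $\lambda\leq C$ and $r$ is large, $s(r,\lambda)$ is bounded. Also $e(r,\lambda)=\lambda M(r)+O(1)$, and likewise at the radius $r/16$. So (\ref{doubling}) gives
\[
e(r,\lambda)\leq C\big(1+e(r/16,\lambda)\big).
\]
Let $\delta\to0$, with $R$ large depending on $\delta$. The first claim of Lemma \ref{equiv}(2) shows that $e(r,\lambda)$ stays bounded. The same lemma then shows that $e(r/16,\lambda)$ and $s(r/16,\lambda)$ tend to zero. So $(r/16,\lambda)$ is the required pair once $\delta$ is small enough. The lower bound on $\lambda$ comes from Step 2.
\end{proof}

\subsection{The renormalisation flow}

\begin{proof}[Proof of Theorem \ref{universal}]
By Proposition \ref{start} and monotonicity, $\lambda(r)\to0$ whenever $R/r\to\infty$. Fix a pair $(r_0,\lambda_0)$ from Proposition \ref{start}, with $\epsilon\ll\epsilon_1$. Let the \emph{periodic scale} $r_1$ be the unique solution of $r\lambda(r)^k=1$.

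For $r\geq r_1$ we have $\lambda(r)/r\leq\lambda(r)^n$. So Proposition \ref{persist} applies on the whole range $\lambda(r_1)/\epsilon_1\leq r\leq r_0/4$. There $\lambda(r/2)/\lambda(r)\geq1-C\epsilon_1$, so $\lambda(r)^n\geq(r/r_0)^{1/2}/C$. We may therefore take
\begin{equation}\label{Es}
\mathcal E\leq C\big(\lambda(r)^n+\lambda(r)/r\big).
\end{equation}
In particular $\lambda(r/2)^{-n}-\lambda(r)^{-n}\leq C$ for $r\geq r_1$. Hence $\lambda(r_1)^{-n}\leq C\log R$, and $1\leq r_1\leq C\log R$.

\emph{Step 1. The linearised solution.} Take any sequence of radii $r$ with $R/r\to\infty$ and $r\lambda^k\to\infty$, where $\lambda=\lambda(r)$. For fixed $L\geq1$, the numbers
\[
\beta(L)=\lambda^{-n}\big(\lambda^2/\lambda(Lr)^2-1\big)
\]
are $O(1+\log L)$ by (\ref{Es}). Consider $v=(x-\lambda^{-2}\mu)/(r\lambda^k)$. The bound on $e(Lr,\lambda(Lr))$ says that
\begin{equation}\label{beta}
\avg_{B_{Lr}}|v-\beta(L)\,m/r|\leq CL,
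\end{equation}
with $C$ independent of $L$.

We apply Lemma \ref{linear} at all the scales $Lr$. The period $\ell/r$ tends to zero. So a subsequence of the $v$ converges to a function on $\fa\times\R=\R^n$. We still call it $v$, and we denote the rescaled coordinates by $(m,y)$. By (\ref{source2}),
\begin{equation}\label{limiteq}
\Lap v=d\sqrt n\;q(m)\,\delta_0(y).
\end{equation}

\emph{Step 2. The logarithmic term.} Let $S_L\subset\R^n$ be the sphere of radius $L$, and put
\[
b(L)=\int_{S_L}\langle v,m\rangle\Big/\int_{S_L}|m|^2 .
\]
Note that $\int_{S_1}|m|^2=k|S^{n-1}|/n$. Apply Green's formula to $v$ and $m$ on the ball of radius $L$. Since $\langle q(m),m\rangle=\min_im_i$, we get
\[
\frac kn|S^{n-1}|\,L^{n+1}b'(L)=-d\sqrt n\;\frac{L^n}{n}\int_{S^{k-1}}\max_im_i ,
\]
where $S^{k-1}$ is the unit sphere in $\fa$. Computing the Gaussian integral of $\max_im_i$ over $\fa$ in polar coordinates gives $\int_{S^{k-1}}\max_im_i=|S^{n-1}|M_n/\sqrt{2\pi}$. By (\ref{gamma}), therefore,
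\[
b(L)=b(1)-\tfrac2n\gamma_n\log L .
\]

By (\ref{beta}), every limit of $\beta(L)$ is within $C$ of $b(L')$ for some $L'\in[L/4,L/2]$. As $\beta(1)=0$, we get $\beta(L)=-\frac2n\gamma_n\log L+O(1)$ in the limit. Since $\lambda(Lr)^{-n}-\lambda^{-n}=\frac n2\beta(L)+o(1)$, we have proved the following. For each $L$, whenever $R/r$ and $r\lambda(r)^k$ are large enough,
\[
\big|\lambda(r)^{-n}-\lambda(Lr)^{-n}-\gamma_n\log L\big|\leq C,
\]
with $C$ independent of $L$.

\emph{Step 3. Summation.} Sum this inequality over the radii $L^jr$. A bounded number of dyadic scales is left over at each end, and these contribute $O_L(1)$. Letting $L\to\infty$ afterwards gives
\[
\lambda(r)^{-n}\sim\gamma_n\log(R/r)\quad\text{for }r_1\leq r\ll R.
\]
In particular $\lambda(r_1)\sim\lambda_*$.

For $\lambda(r_1)/\epsilon_1\leq r\leq r_1$, the bound (\ref{Es}) reads $\mathcal E\leq C\lambda(r_1)/r$. This is summable over dyadic scales, so $\lambda(r)/\lambda(r_1)=1+O(\lambda(r_1)/r)$. For these radii $\log(R/r)\sim\log R$. Both parts of the theorem follow.
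\end{proof}

\begin{rmk}
At the periodic scale $r_1$, the argument of Step 1 also identifies the first order correction. With $\lambda=\lambda(r_1)$, the matrices $\lambda^{-n}(\hat\Gamma^{-1}-I)$ subconverge weakly to $\partial_mv$. Here $v$ is an equivariant solution of the periodic Poisson equation with source (\ref{source2}), which grows at most like $L\log L$ and so is unique up to a multiple of $m$. For $n=3$ this is the linear problem which defines the first order ansatz of \cite[Section 3.1]{Li}.
\end{rmk}

\begin{proof}[Proof of Theorem \ref{thmB}]
The metric $g$ of Theorem \ref{thmA} satisfies (\ref{hyp}) with $R=\delta T/1000$, by Lemma \ref{expdecay}, (K1) and Bishop-Gromov. Theorem \ref{universal}(1) gives the statement about $\Gamma$. The $\TT$-orbits in $B_{8r}$ have diameter $O(\lambda)=o(r)$. So Lemma \ref{chart} at the scale $8r$ gives the Gromov-Hausdorff statement.
\end{proof}

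\section{The Taub-NUT Type Bubble}\label{sec4}

We first prove the uniqueness statement in Theorem \ref{thmC}, and then extract the limit.

\subsection{Uniqueness}

\begin{prop}\label{unique}
There is at most one complete $G$-invariant K\"ahler metric on $\C^n$ with the Euclidean volume form which satisfies (\ref{TN}).
\end{prop}

\begin{proof}
Let $g,g'$ be two such metrics, with invariant potentials $K,K'$ and moment maps $\mu,\mu'$. We are in the affine case of Section \ref{GH}. For $r\geq1$ put $Q_r=\{|z_i|\leq e^r,\ |\zeta|\leq r\}$.

\emph{Step 1. Geometry at infinity.} We have $\lambda(r)\to1$ as $r\to\infty$. By (\ref{pinch}), the pair $(r,1)$ is $o(1)$-flat. By (\ref{TN}) and (A2) applied to $\log|z_i|$, the excess $e(r,1)$ is bounded. By Lemma \ref{equiv}(2) it tends to zero.

We may therefore apply Proposition \ref{persist} with $r_0\to\infty$. This gives $\mathcal E\leq C/r$, and then $1-\lambda(r)\leq C/r$ by summation. Hence
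\[
\avg_{B_r}|x-\mu|\leq C.
\]

Next, $B_r\subset Q_{Cr}$, by (\ref{TN}) and the bound on $\nabla\zeta$. Conversely, take a point of $Q_r$. Flowing along the bounded fields $\xi_c$ for a time $O(r)$, we can move it either into the unit polydisc or onto the locus $\mu=0$. So $Q_r\subset B_{Cr}$ by Lemma \ref{chart}. The same holds for $g'$, and therefore
\begin{equation}\label{mumu}
\avg_{Q_r}|\mu-\mu'|\leq C .
\end{equation}

\emph{Step 2. Polynomial growth of the potentials.} The function $\kappa(\zeta)=-\Phi(0,\zeta)$ is the restriction of $K$ to $\mu=0$. It is continuous and subharmonic on $\C$. For $|\mu|\leq r$ and $|\zeta|$ comparable to $r$, convexity gives
\[
0\leq\Phi(\mu,\zeta)+\kappa(\zeta)\leq\langle\mu,x\rangle\leq Cr^2 .
\]
Let $\chi(\zeta)\geq0$ be a bump function for an annulus of size $r$. Then
\[
\int\chi\Lap\kappa=\int\chi\,W(\mu,\cdot)+O(r^2)\quad\text{for each }|\mu|\leq r.
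\]
Averaging in $\mu$ and using $\Vol(B_{Cr})\leq Cr^{k+2}$, we see that this is $O(r^2)$. So $\Lap\kappa$ has mass $O(r^2)$ on discs of radius $r$. After subtracting from $K$ the real part of an entire function of $\zeta$, we may assume that $\kappa$ is the canonical potential of this measure. Then $\kappa\leq Cr^3$ for $|\zeta|\leq r$.

On $Q_r\cap\{|\zeta|=r\}$ we have $K=\langle\mu,x\rangle-\Phi\leq\langle\mu,x\rangle+\kappa\leq Cr^3$. By the maximum principle in each variable $z_i$, this bound holds on all of $Q_r$. Since $\Lap K=n$, the Harnack inequality gives $|K|\leq Cr^3$ on $Q_r$. We normalise $K'$ in the same way.

\emph{Step 3. Blow-down.} Let $w=K-K'$ and
\[
\mathcal D(r)=\inf_f\sup_{Q_r}|w-\mathrm{Re}\,f(\zeta)|,
\]
where $f$ runs over the polynomials. By Step 2, $\mathcal D(r)\leq Cr^3$. If $\mathcal D\equiv0$, then $w$ is pluriharmonic and $g=g'$. So suppose that $\mathcal D(r)>0$ for large $r$.

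The two metrics have the same volume form. By the arithmetic-geometric mean inequality, $w-\mathrm{Re}\,f$ is superharmonic for $g$ and subharmonic for $g'$. Using (A1) for both metrics, we get
\begin{equation}\label{twosided}
\sup_{Q_r}|w-\mathrm{Re}\,f|\leq C\avg_{Q_{Cr}}|w-\mathrm{Re}\,f| .
\end{equation}

For any $r_j\to\infty$, choose $f_j$ such that $w_j=(w-\mathrm{Re}\,f_j)/\mathcal D(r_j)$ is bounded by 2 on $Q_{r_j}$. By (A5), Lemma \ref{linear} applies to $w_j$ for each of the two metrics. It gives a superharmonic limit for $g$ and a subharmonic limit for $g'$, on a fixed ball in $\fa\times\C$. By (\ref{mumu}), the two rescaled projections differ by a quantity which tends to zero in measure. Approximating the limits in $L^1$ by continuous functions, we see that they coincide. So $w_j$ subconverges to a bounded $S_n$-invariant harmonic function $w_\infty$.

By invariance, the first order Taylor polynomial of $w_\infty$ involves only $\zeta$, so it can be absorbed into $f_j$. With (\ref{twosided}) this proves $\mathcal D(\vartheta r)\leq C\vartheta^2\mathcal D(r)$, for any small $\vartheta$ and all $r$ large depending on $\vartheta$. Consequently
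\[
\mathcal D(r)\geq r^{3/2}/C\quad\text{for large }r.
\]

Now $\xi_cw=\langle\mu-\mu',c\rangle$. So (\ref{mumu}) gives $r_j\avg_{Q_{r_j}}|\xi_cw_j|\to0$. Thus $w_\infty$ does not depend on $m$, and it is the real part of a holomorphic function of $\zeta$. Approximating this function by polynomials and using (\ref{twosided}), we get $\mathcal D(r/C)=o(\mathcal D(r))$ as $r\to\infty$. So $\mathcal D$ grows faster than any power of $r$, contradicting $\mathcal D(r)\leq Cr^3$.
\end{proof}

\subsection{Convergence to the bubble}

\begin{proof}[Proof of Theorem \ref{thmC}]
Let $g$ be the metric of Theorem \ref{thmA} and $R=\delta T/1000$. Then $\lambda_*\sim(\gamma_n\log T)^{-1/n}$. Fix a large $L$, and apply Theorem \ref{universal}(2) with $r=L\lambda_*$.

On $B_r$ we have $|\nabla\zeta|\leq C\lambda_*^k$, so $|\zeta|\leq CL\lambda_*^n$. As $F'(0)=d$, the $z_i$ are coordinates there. Put $\hat z=d^{-1/n}\lambda_*^{-1}z$. In these coordinates the volume form of $\hat g=\lambda_*^{-2}g$ is $1+o(1)$ times the Euclidean one.

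The excess bound gives $\avg_{B_r}|x|\leq CL$. Moreover
\[
\log|\hat z_i|=x_i+\tfrac1n\log|\hat z_1\cdots\hat z_n|\leq|x|+C\log L .
\]
Applying (A1) to $\max(\log|\hat z_i|,0)$, we get
\begin{equation}\label{growth}
\log|\hat z_i|\leq CL\quad\text{on }B_{r/2}.
\end{equation}
By (A3), the $\hat g$-gradients of the $\hat z_i$ are bounded on $B_{r/4}$, by a constant depending on $L$. Together with the volume form, this makes $\hat g$ uniformly equivalent to the Euclidean metric on $B_{r/4}$. The same holds for $\lambda_*^{-2}g_t$. The Evans-Krylov and Schauder estimates then bound all derivatives of both metrics.

Letting $L\to\infty$ along a diagonal subsequence, we obtain a common smooth limit $g_\infty$. It is a complete $G$-invariant K\"ahler metric with the Euclidean volume form, on an open set $U\subset\C^n$ containing $0$. It satisfies (\ref{TN}), by (\ref{growth}) and Theorem \ref{universal}(2).

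The fields $\xi_c$ are bounded, hence complete, so $U$ is invariant under the complexified torus. By Lemma \ref{chart}(2), the function $\hat z_1\cdots\hat z_n$ maps $U$ onto $\C$. Its nonzero fibres are single orbits, and every orbit in its zero fibre comes arbitrarily close to $0$. Hence $U=\C^n$. By Proposition \ref{unique} the limit does not depend on the subsequence.

For $n=2$, the suitably scaled Taub-NUT metric satisfies the hypotheses of Proposition \ref{unique}. For $n=3$, take the metric of \cite[Chapter 2]{Li} with coupling constants $a_{11}=a_{22}=-2a_{12}=2/3$. It is complete, has the standard volume form, and inherits the torus and permutation symmetries of its ansatz \cite[Sections 2.1, 2.9]{Li}. Its fields $\xi_c$ are bounded, with $|\xi_{e_1-e_2}|^2$ tending to $2$ in the generic region at infinity. Since this function is bounded and subharmonic, (A2) shows that its supremum is $2$. The growth condition on $z$ follows from \cite[Section 2.5]{Li}. So this metric equals $g_\infty$.
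\end{proof}

\end{document}
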